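\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\vac}{\mathbf 1}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\Large\bf Modular invariance for rational vertex operator superalgebras without $C_2$-cofiniteness}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

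\begin{abstract}
This paper removes the $C_2$-cofiniteness condition from the modular invariance theorem for strongly finitely generated vertex operator superalgebras. The dimension of the space of genus one functions is bounded in terms of the twisted Zhu algebra alone. It is proved that if such a superalgebra is rational, then its trace functions are modular invariant and its central charge and conformal weights are rational numbers. For a vertex operator algebra, the characters are modular functions on a congruence subgroup.
\end{abstract}

\section{Introduction}

Modular invariance of trace functions underlies much of the theory of rational vertex operator algebras. It was established in \cite{Z}, and extended to twisted modules in \cite{DLM3} and to superalgebras in \cite{DZ2} and \cite{E}. Its consequences include the rationality of the central charge and conformal weights (\cite{AM}, \cite{DLM3}) and the congruence property (\cite{DLN}). All these theorems for vertex operator algebras and superalgebras assume $C_2$-cofiniteness, which supplies differential equations for the trace functions.

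It has been conjectured since \cite{Z} and \cite{DLM1} that this assumption follows from rationality. The conjecture is open; see \cite{SY} for its history and for some algebras generated in low weights. This leaves the question whether rationality itself forces modular invariance and a rational central charge. Earlier generalizations of Zhu's theorem retain a condition on the $C_2$-algebra. In \cite{M} rationality is dropped and $C_2$-cofiniteness is kept, and under that condition the converse of Zhu's theorem is studied in \cite{WY}. In \cite{AK} and \cite{AEL} the algebra is assumed to be quasi-lisse.

This paper answers the question for every strongly finitely generated vertex operator superalgebra $V$ with $V_0=\C\vac$. To commuting automorphisms $g,h$ of finite order we attach a space $\B(g,h)$ of genus one functions. It contains the corresponding trace functions, and $SL_2(\Z)$ permutes these spaces. If $\sigma$ is the parity automorphism, we prove
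$$\dim\B(g,h)\le\dim A_{g\sigma}(V),$$
together with a refinement which is an equality when $A_{g\sigma}(V)$ is finite dimensional and semisimple. Modular invariance for rational $V$ follows. For the rationality of the central charge and of the weights of all simple ordinary twisted modules, it is enough that $A(V)$ be finite dimensional.

The starting point is the theory of the algebra $A_g(V)$ developed in \cite{DZ1}, following \cite{Z} and \cite{DLM2}. Each relation defining this algebra is the limit, at the cusp $q=0$, of a relation satisfied by genus one functions. If the algebra is finite dimensional, every vector can therefore be reduced to a fixed finite dimensional space, up to an error divisible by a positive power of $q$. Without $C_2$-cofiniteness the error may have higher weight than the original vector, and repeating the reduction need not produce a closed differential equation. We repeat it a number of times that depends on $q$ and estimate the result. The remainder is so small that the Phragm\'en--Lindel\"of principle can take the place of the uniqueness theorem for differential equations.

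We do not prove that $V$ is $C_2$-cofinite, and we do not remove strong finite generation. The latter is the $C_1$-cofiniteness of \cite{L}. It is much weaker than $C_2$-cofiniteness, and it holds, for example, for every quotient of an affine or Virasoro vertex operator algebra.

Section 2 recalls twisted modules and describes $A_g(V)$ in the flat coordinate. Section 3 estimates the action of modes. The space $\B(g,h)$ is introduced in Section 4, and its dimension is bounded in Section 5. Section 6 contains the theorems on modular invariance, rationality and the congruence property. Two examples are discussed in Section 7.

\section{Twisted modules and the algebra $A_g(V)$}

We use the definitions of \cite{DZ1}. Throughout, $V=\bigoplus_{n\in\frac12\Z_+}V_n$ is a vertex operator superalgebra of central charge $c$ with $V_0=\C\vac$, where $\Z_+$ includes $0$. The even part consists of the integral weights, and $\tilde a\in\{0,1\}$ is the parity of $a$. We assume that $V$ is {\em strongly finitely generated}: there is a finite set $\E$ of homogeneous vectors of positive weight such that $V$ is spanned by the words
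\begin{equation}\label{word}
a^1_{-n_1}\cdots a^r_{-n_r}\vac\qquad(a^i\in\E,\ n_i\ge1).
\end{equation}
Fix a finite group $G$ of automorphisms containing $\sigma$, and an even integer $T>0$ divisible by $|G|$.

Let $g\in G$, and let $M=\bigoplus_{n\in\frac1T\Z_+}M(n)$ be an admissible $g$-twisted module. For homogeneous $v$ put $v(k)=v_{k+\wt v-1}$. This operator lowers degrees by $k$. Put $o(v)=v(0)$, and extend both notations linearly. We call $M$ a {\em lowest weight module} if it is generated by $M(0)$, the space $M(0)$ is nonzero and finite dimensional, and $L(0)$ acts on it as a scalar $\Delta_M$. The superalgebra $V$ is {\em $g$-rational} if all admissible $g$-twisted modules are completely reducible, and {\em rational} if this holds for $g=1$.

\begin{thm}[\cite{DZ1}]\label{DZ}
The space $A_g(V)=V/O_g(V)$ is an associative algebra, and it acts on $M(0)$ by $v\mapsto o(v)$. The map $M\mapsto M(0)$ is a bijection between the isomorphism classes of simple admissible $g$-twisted modules and of simple $A_g(V)$-modules. If $V$ is $g$-rational, then $A_g(V)$ is finite dimensional and semisimple.
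\end{thm}

Set $Y[a,z]=Y(e^{zL(0)}a,e^z-1)$. By \cite{Z} (see also \cite{DZ2}) there is a linear automorphism $R$ of $V$, commuting with $G$, such that
$$R\vac=\vac,\qquad R\omega=\omega-\tfrac c{24}\vac,\qquad RY(a,z)b=Y[Ra,z]Rb,$$
and $Rv-v$ has lower weight than $v$. For a Laurent series $f$ write
$$a\la f\ra=\Res_zf(z)Y(a,z).$$

For a $T$-th root of unity $\mu$, let $N(\mu)$ be the space of meromorphic functions with poles only in $2\pi i\Z$ such that $f(z+2\pi i)=\mu f(z)$ and $f(z)\to0$ as $\re z\to\pm\infty$. If $\mu=e^{2\pi i\alpha}$ with $0<\alpha<1$, it is spanned by $e^{\alpha z}/(e^z-1)$ and its derivatives. If $\mu=1$, it is spanned by the derivatives of positive order of
$$\xi(z)=\frac1{e^z-1}+\frac12 .$$
Hence $|f|=\sup_{|\re z|\ge1}e^{|\re z|/T}|f(z)|$ is finite for $f\in N(\mu)$.

Let $O$ be the span of the vectors $a\la f\ra b$ with $ga=\mu a$ and $f\in N(\mu)$. Make the substitution $z\mapsto e^z-1$ in the definition of $O_{g\sigma}(V)$, in the product, and in the formula for the opposite product in \cite[Section 3]{DZ1}. Since $(L(-1)a)\la f\ra=-a\la f'\ra$, we obtain the following.

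\begin{lem}\label{flat}
The map $R$ identifies $V/O$ with $A_{g\sigma}(V)$. Eigenvectors of $g$ with eigenvalue different from $1$ lie in $O$. For $g$-fixed vectors $a,b$, the classes of $a\la\xi+\frac12\ra b$ and $a\la\xi-\frac12\ra b$ are $a*b$ and $(-1)^{\tilde a\tilde b}b*a$.
\end{lem}

\section{The growth of modes}

We may assume that $\E$ is a basis of a $G$-stable space. Let $\|v\|$ be the infimum of the sums of the absolute values of the coefficients, taken over all expressions of $v$ in the words (\ref{word}). There are finitely many words of each weight, so this is a norm. A homogeneous change of the basis $\E$ changes it on $V_{\le p}$ by a factor at most $C^p$. This will be harmless, so we take $\E$ to consist of eigenvectors for whichever commuting automorphisms are being considered.

A quantity is {\em moderate in $p$} if it is at most $\exp(C(p+1)^C)$ for a constant $C$ independent of $p$. A sum or product of polynomially many quantities with a common moderate bound is moderate. The letter $C$ denotes constants which may change from line to line.

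Let $M$ be a lowest weight $g$-twisted module. Given $a\in\E$, choose $m\in\Q$ such that $ga=e^{2\pi im}a$ and $k_0=m-\wt a+1$ lies in $[0,1)$. For $j\ge1$ the twisted Jacobi identity gives
\begin{align}\label{jac}
(a_{-j}b)(k)={}&\sum_{i\ge0}(-1)^i\binom{-j}{i}a(k_0-j-i)\,b(k-k_0+j+i)\nonumber\\
&-(-1)^{j+\tilde a\tilde b}\sum_{i\ge0}(-1)^i\binom{-j}{i}b(k-k_0-i)\,a(k_0+i)\\
&-\sum_{i\ge1}\binom mi(a_{i-j}b)(k).\nonumber
\end{align}
In the first sum the mode of $a$ raises degrees, and in the second it does not. So if (\ref{jac}) acts between degrees at most $n$, all intermediate degrees are at most $n$, and only $i\le n$ contribute to these two sums. The vectors $b$ and $a_{i-j}b$ have lower weight than $a_{-j}b$. Induction on the weight proves the next lemma.

\begin{lem}\label{expand}
For $v\in V_p$ there is a constant $C_v$ with the following property. Between any two degrees at most $n$, the operator $v(k)$ is a linear combination of products $a^1(k_1)\cdots a^r(k_r)$, with $a^i\in\E$ and $\sum\wt a^i\le p$, which pass only through degrees at most $n$. The absolute values of the coefficients have sum at most $(n+2)^{C_v}$.
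\end{lem}

The following is a quantitative form of the usual spanning argument (cf. \cite{KL}).

\begin{lem}\label{norms}
We have $\dim M(n)\le Ce^{C\sqrt n}$. For each $n$ there is a norm $\|\cdot\|_n$ on $\bigoplus_{l\le n}M(l)$ in which every $a(k)$ with $a\in\E$, acting between degrees at most $n$, has norm at most $(n+2)^C$. For $M=V$ we can arrange that $\|v\|\le\|v\|_n\le(n+2)^{Cn}\|v\|$.
\end{lem}

\begin{proof}
Call $a(k)$, $a\in\E$, {\em creating} if $k<0$. For the last assertion, where $M=V$, call it creating if $k\le-\wt a$ instead. In both cases the other modes map $M(0)$ into itself. A {\em monomial} $w$ is a product of creating modes applied to a member of a fixed basis of $M(0)$. Its {\em order} $\delta(w)$ is the sum of the weights of the generators occurring in it. A monomial of degree at most $n$ has at most $Tn$ factors.

Put $P=(n+2)^K$, with $K$ large and independent of $n$. We claim that if $w$ and $a(k)w$ have degree at most $n$, then
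\begin{equation}\label{claim}
a(k)w=\sum_sc_sw_s,\qquad\sum_s|c_s|P^{\delta(w_s)}\le P^{\delta(w)+\wt a},
\end{equation}
where the $w_s$ are monomials of order at most $\delta(w)+\wt a$. Use induction on $\delta(w)+\wt a$. There is nothing to prove if $a(k)$ is creating. Otherwise move $a(k)$ to the right. The term in which it reaches $M(0)$ contributes at most $CP^{\delta(w)}$ to the sum in (\ref{claim}). Each of the other terms contains a supercommutator
$$[a(k),b(l)]=\sum_{i\ge0}\binom{k+\wt a-1}{i}(a_ib)(k+l),\qquad b\in\E,$$
acting between degrees at most $n$. Here $|k|\le n$ and $\wt(a_ib)\le\wt a+\wt b-1$, and only finitely many vectors $a_ib$ occur. Expand their modes by Lemma \ref{expand} and apply the induction hypothesis to one factor at a time. The total contribution is at most $(n+2)^CP^{\delta(w)+\wt a-1}$, with $C$ independent of $K$. Since $\wt a\ge\frac12$, the claim follows for large $K$.

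In particular the monomials span $M$. Let $\|x\|_n$ be the infimum of $\sum|c_s|P^{\delta(w_s)}$ over all expressions $x=\sum c_sw_s$. This norm has the required properties.

The same commutator formula shows that exchanging two creating modes changes a monomial, up to sign, by monomials of lower order. So the monomials whose factors are in a fixed order span $M$. Thus $\dim M(n)$ is at most $\dim M(0)$ times the coefficient of $q^n$ in $\prod_{l\ge1}(1-q^{l/T})^{-|\E|}$, which is at most $e^{C\sqrt n}$.
\end{proof}

\begin{prop}\label{est}
{\rm(i)} If $x$, $y$ and $x_jy$ are homogeneous of weight at most $p$, then $\|x_jy\|\le K_p\|x\|\|y\|$ and $\|Rx\|\le K_p\|x\|$, with $K_p$ moderate.

{\rm(ii)} Let $v\in V_{\le p}$, and let $\phi$ be an operator of finite order on $M(n)$ commuting with $o(v)$. Then
$$|\tr_{M(n)}\phi\,o(v)|\le K_pe^{C\sqrt n}\|v\|,$$
where $K_p$ is moderate and $C$ is independent of $p$ and $n$.
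\end{prop}

\begin{proof}
Fix $n$. Let $\beta_p$ be the least number such that every $v(k)$ with $v\in V_{\le p}$, acting between degrees at most $n$, has norm at most $\beta_p\|v\|$ for $\|\cdot\|_n$. Apply (\ref{jac}) to a word $a_{-j}b$ of weight $p$. Lemma \ref{norms} for $V$ gives $\|a_{i-j}b\|\le(p+2)^{C(p+1)}$, and the binomial coefficients are at most $(n+p+2)^{C(p+1)}$. Hence $\beta_p\le(n+p+2)^{C(p+1)}\beta_{p-1/2}$, and
$$\beta_p\le(n+p+2)^{C(p+1)^2}.$$
Taking $M=V$ and $n=p$ gives the first inequality in (i).

For the second, use $R(a_{-j}b)=\Res_zz^{-j}Y[Ra,z]Rb$. By Cauchy's estimate, the operator applied here to $Rb$ is a combination of modes of the finitely many homogeneous components of $Ra$, with coefficients at most $C^{p+1}$. A word of weight $p$ has at most $2p$ factors, so the bound is moderate.

The eigenvalues of $\phi\,o(v)$ have absolute value at most $\beta_p\|v\|$. The inequality $x^N\le(2N)!\,e^{\sqrt x}$ shows that $\beta_p$ is at most $e^{\sqrt n}$ times a quantity moderate in $p$. Now (ii) follows from the bound on $\dim M(n)$.
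\end{proof}

\section{The space $\B(g,h)$}

Let $g,h\in G$ commute. For $\tau$ in the upper half plane put
$$q=e^{2\pi i\tau},\qquad\nu(\tau)=\frac{1+|\tau|^2}{\im\tau}.$$
Let $E_\tau(\mu,\lambda)$ be the space of meromorphic functions with poles only in $2\pi i(\Z+\Z\tau)$ such that
$$f(z+2\pi i)=\mu f(z),\qquad f(z+2\pi i\tau)=\lambda^{-1}f(z).$$
Every $f\in N(\mu)$ gives such a function, namely
\begin{equation}\label{per}
f^\tau(z)=\sum_{n\in\Z}\lambda^nf(z+2\pi in\tau).
\end{equation}
For $\mu=1$ we also need $e_\lambda(z)=(e^z-\lambda^{-1})/(e^z-1)$ and
$$e_\lambda^\tau(z)=e_\lambda(z)+\sum_{n\ge1}\lambda^n\bigl(e_\lambda(z+2\pi in\tau)-\lambda^{-1}\bigr)+\sum_{n\ge1}\lambda^{-n}\bigl(e_\lambda(z-2\pi in\tau)-1\bigr).$$
Comparison of principal parts shows that these functions span $E_\tau(\mu,\lambda)$. Finally put
$$\xi_\tau(z)=\xi(z)+\sum_{n\ge1}\bigl(\xi(z+2\pi in\tau)+\xi(z-2\pi in\tau)\bigr).$$
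This function is odd, has period $2\pi i$, and satisfies $\xi_\tau(z+2\pi i\tau)=\xi_\tau(z)-1$.

\begin{de}
The space $\B(g,h)$ consists of the functions $S(v,\tau)$ which are linear in $v\in V$, holomorphic in $\tau$, and zero for odd $v$, and which satisfy the following conditions.
\begin{itemize}
\item[(B1)] $S(a\la f\ra b,\tau)=0$ whenever $ga=\mu a$, $ha=\lambda a$, $b\in V$ and $f\in E_\tau(\mu,\lambda)$.
\item[(B2)] $\frac1{2\pi i}\partial_\tau S(v,\tau)=S(\omega\la\xi_\tau\ra v,\tau)$.
\item[(B3)] There is a constant $C$ such that, for all $p$, $\tau$ and $v\in V_{\le p}$,
$$|S(v,\tau)|\le\exp\bigl(C(p+1)^C+C\nu(\tau)\bigr)\|v\|.$$
\end{itemize}
\end{de}

Conditions (B1) and (B2) are those of \cite{Z} and \cite{DLM3}. Condition (B3) will replace $C_2$-cofiniteness.

For $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{smallmatrix}\right)\in SL_2(\Z)$ put $\kappa=\gamma_3\tau+\gamma_4$ and
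$$(g,h)\gamma=(g^{\gamma_1}h^{\gamma_3},g^{\gamma_2}h^{\gamma_4}),\qquad(S|\gamma)(v,\tau)=S(\kappa^{-L(0)}v,\gamma\tau).$$

\begin{prop}\label{mod}
The map $S\mapsto S|\gamma$ is an isomorphism from $\B(g,h)$ onto $\B((g,h)\gamma)$.
\end{prop}

\begin{proof}
For either choice of $\kappa^{1/2}$ we have
$$\kappa^{-L(0)}a\la f\ra b=\kappa\,(\kappa^{-L(0)}a)\la f(\kappa z)\ra\kappa^{-L(0)}b.$$
If $f\in E_\tau(\mu^{\gamma_1}\lambda^{\gamma_3},\mu^{\gamma_2}\lambda^{\gamma_4})$, then $f(\kappa z)\in E_{\gamma\tau}(\mu,\lambda)$. This proves (B1).

Comparison of poles and quasi-periods gives $\xi_{\gamma\tau}(z)=\kappa\bigl(\xi_\tau(\kappa z)+\gamma_3z/2\pi i\bigr)$. Since $\omega\la z\ra=L(0)$, it follows that
$$\kappa^{-L(0)}\Bigl(\omega\la\xi_\tau\ra+\frac{\gamma_3}{2\pi i\kappa}L(0)\Bigr)=\kappa^{-2}\omega\la\xi_{\gamma\tau}\ra\kappa^{-L(0)},$$
and the chain rule gives (B2).

Finally, $\nu(\gamma\tau)\le C\nu(\tau)$ and $|\kappa|^{-p}\le\nu(\tau)^p\le\lceil p\rceil!\,e^{\nu(\tau)}$. This proves (B3). The inverse map is given by $\gamma^{-1}$.
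\end{proof}

Put $\theta=h^{-1}\sigma$. Let $M$ be a lowest weight $g\sigma$-twisted module, and let $\phi$ be a degree preserving operator of finite order with $\phi Y_M(v,z)\phi^{-1}=Y_M(\theta v,z)$. The {\em trace function} of $(M,\phi)$ is zero on odd vectors, and on even vectors it is
$$S_M(v,\tau)=\tr_M\phi\,o(Rv)\,q^{L(0)-c/24}.$$

\begin{prop}\label{trace}
The series $S_M$ converges and belongs to $\B(g,h)$.
\end{prop}

\begin{proof}
The trace vanishes on eigenvectors of $h$ with eigenvalue different from $1$. For even $h$-fixed $v$, the operators $\phi$ and $o(Rv)$ commute. Proposition \ref{est} gives
$$|S_M(v,\tau)|\le K_p\|v\|\,|q^{\Delta_M-c/24}|\sum_ne^{C\sqrt n}|q|^n.$$
The sum is at most $Ce^{C/\im\tau}$. This proves convergence and (B3).

Conditions (B1) and (B2) are Zhu's recursion formulas (\cite{Z}, \cite{DLM3}, \cite{DZ2}). They are identities of formal $q$-series and use no cofiniteness. We recall the calculation in the present conventions. Let $a,b$ have the same parity and inverse eigenvalues; otherwise all terms vanish. Write $a[k]=(Ra)(k)$ and $\tr'X=\tr_M\phi Xq^{L(0)-c/24}$. Let $f$ be one of the spanning functions above, with expansions $\sum f_k^\pm e^{kz}$ on the strips $0<\pm\re z<2\pi\im\tau$. The Jacobi identity gives
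$$S_M(a\la f\ra b,\tau)=\sum_k\Bigl(f_k^+\tr'a[k]b[-k]-(-1)^{\tilde a}f_k^-\tr'b[-k]a[k]\Bigr).$$
Quasi-periodicity gives $f_k^+=\lambda q^kf_k^-$, and cyclicity of the trace gives
$$\tr'a[k]b[-k]=(-1)^{\tilde a}\lambda^{-1}q^{-k}\tr'b[-k]a[k].$$
So all terms cancel. For $a=\omega$ and $f=\xi_\tau$ the same cancellation occurs, except that $f_0^+-f_0^-=1$. The remaining term is $\tr'(L(0)-c/24)o(Rb)$, which is (B2).
\end{proof}

\section{The dimension of $\B(g,h)$}

In this section $A=A_{g\sigma}(V)$ is assumed to be finite dimensional. Let $O'$ be the sum of $O$, the odd part of $V$, and the span of the vectors $a\la e_\lambda\ra b$ with $ga=a$ and $ha=\lambda a$. By Lemma \ref{flat}, the dual of $V/O'$ is the space of linear forms $t$ on $A$ which vanish on the odd part and satisfy
\begin{equation}\label{twtr}
t(x*y)=t(y*\theta x).
\end{equation}
Let $D$ be its dimension, and choose $u_1,\dots,u_D\in V$ representing a basis of $V/O'$.

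Let $O_\tau$ be the span of the odd vectors and the vectors in (B1). We say that $x\in V$ has {\em cost at most $K$ in weight $n$} if, for every $\tau$ with $\im\tau\ge1$, there is $e\in V_{\le n}$ such that
$$x-e\in O_\tau,\qquad\|e\|\le K|q|^{1/T}.$$
Cost is subadditive.

\begin{lem}\label{cost}
Let $ga=\mu a$, $ha=\lambda a$, $f\in N(\mu)$ and $\wt a+\wt b\le p$. Then $a\la f\ra b$ has cost at most $K_p|f|\|a\|\|b\|$ in weight $p$, with $K_p$ moderate. Every element of $O'$ has finite cost in some weight.
\end{lem}

\begin{proof}
Take $e=a\la f-f^\tau\ra b$. By (\ref{per}), the function $f-f^\tau$ is holomorphic on $|z|\le1$ and is bounded there by $C|f||q|^{1/T}$. Its Taylor coefficients satisfy the same bound. Only the vectors $a_ib$ with $i\ge0$ occur in $e$, so Proposition \ref{est}(i) applies. The same argument works for $e_\lambda$.
\end{proof}

\begin{lem}\label{reduce}
There are an integer $N_0$ and moderate numbers $K_p$ such that every $v\in V_{\le p}$ can be written as
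$$v=\sum_{i=1}^D\alpha_iu_i+x,$$
where $\sum|\alpha_i|\le K_p\|v\|$ and $x$ has cost at most $K_p\|v\|$ in weight $p+N_0$.
\end{lem}

\begin{proof}
Write $v\approx v'$ if $v-v'$ is the sum of a vector in $V_{\le p-1/2}$ of moderate norm and a vector of moderate cost in weight $p+N_0$. We show, with uniform bounds, that every word (\ref{word}) of weight $p>p_0$ is $\approx0$, where $p_0$ is a constant. Applying this at most $2p$ times reduces the lemma to $V_{\le p_0}$. On that finite dimensional space it follows from the last assertion of Lemma \ref{cost}.

First let $a,b$ be homogeneous eigenvectors of moderate norm, with $ga=\mu a$ and $\wt(a_{-j}b)=p$. Suppose that $j\ge2$, or that $j=1$ and $\mu\ne1$. A multiple $f\in N(\mu)$ of a derivative of $e^{\alpha z}/(e^z-1)$ or of $\xi$ has leading term $z^{-j}$. By Cauchy's estimate, $|f|$ and the Laurent coefficients of $f$ which act nontrivially are moderate. Since $a\la f\ra b-a_{-j}b$ has lower weight, Lemma \ref{cost} gives
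\begin{equation}\label{lead}
a_{-j}b\approx0.
\end{equation}

Next we use the identities
\begin{align}
[a_{-1},b_{-j}]&=\sum_{i\ge0}(-1)^i(a_ib)_{-1-j-i},\label{c1}\\
(a_{-1}b)_{-1}&=a_{-1}b_{-1}+\sum_{i\ge1}a_{-1-i}b_{i-1}+(-1)^{\tilde a\tilde b}\sum_{i\ge0}b_{-2-i}a_i.\label{c2}
\end{align}
Call $\sum\|b\|\|b'\|$ the size of a sum of vectors $b_{-j}b'$ with $j\ge2$. By (\ref{c1}), applying $a_{-1}$ with $a\in\E$ gives another such sum and multiplies the size by a moderate factor. A word has at most $2p$ factors. So (\ref{lead}) shows that a word with some $n_i\ge2$ is $\approx0$. It also shows that, modulo $\approx$, the factors of a word with all $n_i=1$ may be permuted with the usual signs. If one of these factors is not fixed by $g$, move it to the left and use (\ref{lead}) again.

It remains to treat words in the modes $a_{-1}$ with $a\in\E$ and $ga=a$. For each such $a$, the vectors $(a\la\xi+\frac12\ra)^n\vac$ are linearly dependent modulo $O$, because $A$ is finite dimensional. So there are $N_a$ and a $g$-fixed vector $x^a\in O$ such that
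$$x^a=(a_{-1})^{N_a}\vac+\text{terms of lower weight}.$$
If $p_0$ is large, our word contains some $a$ at least $N_a$ times. After permuting factors it is $\pm(a_{-1})^{N_a}w$ for a word $w$. By (\ref{c2}) and (\ref{lead}),
$$(a_{-1})^{N_a}w\approx\bigl((a_{-1})^{N_a}\vac\bigr)_{-1}w\approx x^a\la\xi\ra w.$$
Write $x^a$, once and for all, as a finite sum of vectors $u\la f\ra u'$. Here $u,u'$ are homogeneous eigenvectors with $gu=\mu u$ and $gu'=\mu^{-1}u'$, and $f\in N(\mu)$. The Jacobi identity gives
\begin{align*}
(u\la f\ra u')\la\xi\ra w={}&\sum_{j\ge0}\frac{(-1)^j}{j!}\,u\la f^{(j)}\ra\,u'\la z^j\xi\ra w\\
&-(-1)^{\tilde u\tilde u'}\sum_{j\ge0}\frac1{j!}\,u'\la f^{(j)}(-z)\xi(z)\ra\,u_jw.
\end{align*}
Choose $N_0$ larger than all the numbers $\wt u+\wt u'$. Then only $j\le p+N_0$ contribute. The functions $f^{(j)}\in N(\mu)$ and $f^{(j)}(-z)\xi(z)\in N(\mu^{-1})$ have moderate size $|\cdot|$. By Lemma \ref{cost}, every term has moderate cost in weight $p+N_0$. Hence $x^a\la\xi\ra w\approx0$.
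\end{proof}

We need one standard fact about holomorphic functions.

\begin{lem}\label{PL}
Let $F$ be holomorphic on the upper half plane, with $|F(\tau)|\le Ce^{C\nu(\tau)}$. If $|F(iy)|\le Ce^{-y^\alpha}$ for some $\alpha>1$ and all $y\ge1$, then $F=0$.
\end{lem}

\begin{proof}
Choose $1<\beta<\alpha$. On the sector $|\arg w|\le\pi/2\beta$ we have $\nu(i+iw)\le C(1+|w|)$. So for large $C'$ the function
$$H(\zeta)=F(i+i\zeta^{1/\beta})\exp(-C'\zeta^{1/\beta})$$
is bounded on $\re\zeta\ge0$. On the positive axis it is $O(\exp(-\zeta^{\alpha/\beta}))$. For any $k>0$, the Phragm\'en--Lindel\"of principle in the two quadrants shows that $H(\zeta)e^{k\zeta}$ is bounded. It is then bounded by its supremum on the imaginary axis, which is independent of $k$. Thus $H=0$.
\end{proof}

The following is the main result of the paper.

\begin{thm}\label{main}
If $A_{g\sigma}(V)$ is finite dimensional, then $\dim\B(g,h)\le D$. In particular $\dim\B(g,h)\le\dim A_{g\sigma}(V)$.
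\end{thm}

\begin{proof}
Suppose that $\B(g,h)$ has a subspace of dimension $D+1$, and give it a norm. Choose $C\ge1$ such that (B3) holds with this constant on the unit sphere, and such that the numbers in Lemma \ref{reduce} satisfy $K_p\le\exp(C(p+1)^C)$. For $S$ on the unit sphere and $y\ge1$ put
$$s(y)=\bigl(S(u_1,iy),\dots,S(u_D,iy)\bigr).$$
Set $\eta=1/2C$ and $\alpha=1+\eta/2$. We claim that for every $p$ there is a constant $K_p'$, independent of $S$, with
\begin{equation}\label{key}
|S(v,iy)|\le K_p'\|v\|\bigl(|s(y)|+e^{-y^\alpha}\bigr)\qquad(v\in V_{\le p},\ y\ge1).
\end{equation}
For bounded $y$ this follows from (B3), so let $y$ be large. By Lemma \ref{reduce} and (B1),
$$S(v,iy)=\sum_i\alpha_iS(u_i,iy)+S(e_1,iy),$$
where $e_1\in V_{\le p+N_0}$ and $\|e_1\|\le K_pe^{-2\pi y/T}\|v\|$. Apply the same reduction to $e_1$, and continue for $m=\lfloor y^\eta\rfloor$ steps. All weights which occur are at most $p+mN_0$, and
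$$C(p+mN_0+1)^C\le C'\sqrt y,$$
with $C'$ depending only on $p$. So each step multiplies the norm of the remainder by at most $e^{C'\sqrt y-2\pi y/T}\le e^{-\pi y/T}$. The accumulated coefficients of the $S(u_i,iy)$ are bounded by
$$\Bigl(K_p+e^{C'\sqrt y}\sum_{l\ge1}e^{-\pi ly/T}\Bigr)\|v\|\le(K_p+1)\|v\|.$$
Since $\nu(iy)\le2y$, condition (B3) bounds the last remainder by
$$|S(e_m,iy)|\le\exp\bigl(C'\sqrt y+2Cy-\pi my/T\bigr)\|v\|\le e^{-y^\alpha}\|v\|.$$
This proves (\ref{key}).

For $y\ge1$ the vectors $\omega\la\xi_{iy}\ra u_i$ have bounded weight and bounded norm. So (B2) and (\ref{key}) give a constant $L$, independent of $S$, such that
$$|s'(y)|\le L\bigl(|s(y)|+e^{-y^\alpha}\bigr).$$
Given $Y\ge1$, some $S$ on the unit sphere satisfies the $D$ linear conditions $s(Y)=0$. For this $S$ and $1\le y\le Y$, Gronwall's inequality gives
$$|s(y)|\le L\int_y^Ye^{L(t-y)}e^{-t^\alpha}dt\le Le^{-y^\alpha}\int_0^\infty e^{Lr-r^\alpha}dr.$$
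Let $Y\to\infty$. By compactness of the sphere there is $S\ne0$ for which the final bound holds for all $y\ge1$. Then (\ref{key}) gives $S(v,iy)=O(e^{-y^\alpha})$ for every $v$. By (B3) and Lemma \ref{PL} we have $S=0$, a contradiction.
\end{proof}

\section{Modular invariance and rationality}

The {\em leading coefficient} of a trace function $S_M$ is the even part of the linear form $v\mapsto\tr_{M(0)}\phi\,o(Rv)$. Trace functions with linearly independent leading coefficients are linearly independent. Indeed, the substitution $\tau\mapsto\tau+T$ separates a linear relation according to the classes of $\Delta_M$ modulo $\frac1T\Z$. Within one class, consider the lowest power of $q$.

\begin{thm}\label{span}
Suppose that $A_{g\sigma}(V)$ is finite dimensional and semisimple, as is the case if $V$ is $g\sigma$-rational. Then $\B(g,h)$ has a basis consisting of trace functions of simple $g\sigma$-twisted modules.
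\end{thm}

\begin{proof}
A linear form satisfying (\ref{twtr}) vanishes on every matrix block of $A$ which is moved by $\theta$. On a stable block $\operatorname{End}U$, the automorphism $\theta$ is conjugation by some $\phi_U$, and the form is a multiple of $x\mapsto\tr_U\phi_Ux$. So the even parts of these forms span the dual of $V/O'$. Choose $D$ of them which form a basis.

Let $M$ be the simple module with $M(0)=U$. By Theorem \ref{DZ}, twisting $M$ by $\theta$ gives an isomorphic module. So a multiple of $\phi_U$ extends to an operator $\phi$ on $M$ implementing $\theta$. Some power of $\phi$ is a scalar, and we may rescale $\phi$ to have finite order. Proposition \ref{trace} now gives $D$ linearly independent elements of $\B(g,h)$. They form a basis by Theorem \ref{main}.
\end{proof}

Combining this with Propositions \ref{mod} and \ref{trace} gives the modular invariance theorem.

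\begin{thm}\label{zhu}
Let $V$ be a strongly finitely generated vertex operator superalgebra with $V_0=\C\vac$.

{\rm(i)} Let $S_M\in\B(g,h)$ be a trace function, and let $(g,h)\gamma=(g',h')$. If $V$ is $g'\sigma$-rational, then $S_M|\gamma$ is a linear combination of trace functions in $\B(g',h')$ of simple $g'\sigma$-twisted modules.

{\rm(ii)} Suppose that $V$ is rational, with simple modules $M_1,\dots,M_r$, and take $\phi=1$ on each of them. Let $\Gamma=SL_2(\Z)$ if $V$ is purely even. Otherwise let $\Gamma$ be the theta group, defined by $\gamma_1+\gamma_3\equiv\gamma_2+\gamma_4\equiv1\pmod2$. For each $\gamma\in\Gamma$ there are constants $\rho_{ij}(\gamma)$ such that
$$S_{M_i}(v,\gamma\tau)=(\gamma_3\tau+\gamma_4)^{\wt v}\sum_j\rho_{ij}(\gamma)S_{M_j}(v,\tau)$$
for all even homogeneous $v$.
\end{thm}

Part (ii) is the case $(g,h)=(\sigma,\sigma)$, whose stabilizer is $\Gamma$. It requires no assumption on the $\sigma$-twisted modules. The next theorem does not require semisimplicity.

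\begin{thm}\label{rat}
Suppose that $A(V)$ is finite dimensional, as is the case if $V$ is rational. Then $c\in\Q$. For every automorphism $g$ of finite order there are only finitely many simple ordinary $g$-twisted modules, and their conformal weights are rational.
\end{thm}

\begin{proof}
Take $G=\la g,\sigma\ra$. The trace functions of lowest weight $g$-twisted modules with $\phi=1$ lie in $\B(g\sigma,\sigma)$. By Proposition \ref{mod}, this space is isomorphic to $\B(\sigma,g^{-1}\sigma)$, which is finite dimensional by Theorem \ref{main}.

The characters of inequivalent finite dimensional simple $A_g(V)$-modules are linearly independent. The even part of the character of $U$ is the average of the characters of $U$ and of its twist by $\sigma$. So simple ordinary modules in different $\sigma$-orbits have linearly independent trace functions, and there are finitely many of them.

For the remaining assertions we follow the Galois argument of \cite{AM} (cf. \cite{DLM3}). Let $M$ be a lowest weight $g$-twisted module, and write
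$$F(\tau)=S_M(\vac,\tau)=q^\ell\sum_n\dim M(n)\,q^n,\qquad\ell=\Delta_M-c/24.$$
The orbit of $(g\sigma,\sigma)$ is finite, so the functions $F(\gamma\tau)$ span a finite dimensional space $W$. Let $j$ be the modular invariant. The monic differential operator in $d/dj$ with solution space $W$ has coefficients which are quotients of Wronskian minors. These minors transform by the same character of $SL_2(\Z)$, and by (B3) they have at most exponential growth at the cusp. Hence the coefficients belong to $\C(j)$.

Let $\psi$ be a field automorphism of $\C$, and put $\epsilon=\psi(\ell)-\ell$. Apply $\psi$ to the differential equation, regarded as an identity of formal series. Since $j$ and $q^{-\ell}F$ have integer coefficients, $q^\epsilon F$ also satisfies a linear differential equation over $\C(j)$. Its transforms under $SL_2(\Z)$ therefore span a finite dimensional space $W'$.

All the functions $e^{2\pi i\epsilon\gamma\tau}$ lie in the field generated by $W$ and $W'$, which has finite transcendence degree over $\C$. If $\epsilon\ne0$, the functions $\exp(-2\pi i\epsilon/(\tau+n))$, $n\ge1$, are algebraically independent. This is because distinct monomials in them are exponentials of rational functions with nonconstant differences. So $\epsilon=0$ for all $\psi$, and $\ell\in\Q$. Taking $g=1$ and $M=V$ gives $c\in\Q$. It follows that $\Delta_M\in\Q$ in general.
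\end{proof}

\begin{coro}
Let $V$ be a strongly finitely generated rational vertex operator algebra with $V_0=\C\vac$. Then the characters of its simple modules are modular functions on a congruence subgroup.
\end{coro}

\begin{proof}
We use the following theorem from \cite[Section 7.3]{CDT}. If the components of a holomorphic vector-valued modular form for $SL_2(\Z)$ have expansions in $\Z[[q^{1/N}]]$ for some $N$, then they are modular forms on a congruence subgroup.

Choose a basis, consisting of characters, for the span of the characters. Multiply it by a sufficiently large power of the discriminant form. By Theorems \ref{zhu} and \ref{rat}, the result satisfies these hypotheses.
\end{proof}

\section{Examples}

We compare the results with two families whose trace functions are known.

First let $V$ be the rank one Heisenberg vertex operator algebra, and let $\vartheta$ be the automorphism which changes the sign of its generator. This algebra is strongly finitely generated and is not $C_2$-cofinite. We have $A_\vartheta(V)=\C$, so $\B(\vartheta,1)$ is spanned by the trace function of the twisted Fock module. The trace of $V$ with $\phi=\vartheta$ lies in $\B(1,\vartheta)$, and Proposition \ref{mod} carries it to a multiple of that function. At $v=\vac$ this is the classical relation between the quotients $\eta(\tau)/\eta(2\tau)$ and $\eta(\tau)/\eta(\tau/2)$ of Dedekind's function.

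On the other hand, $A(V)$ is a polynomial ring. The untwisted Fock modules give infinitely many independent elements of $\B(1,1)$, and their weights can be irrational. So the hypotheses on the Zhu algebra in Theorems \ref{main} and \ref{rat} cannot be omitted.

Next let $V$ be generated by $l$ free fermions, as in \cite[Section 7]{DZ1}. Then $A(V)=\C$, and Theorem \ref{span} gives $\dim\B(\sigma,\sigma)=1$. By Proposition \ref{mod} we also have $\dim\B(1,\sigma)=1$. The proof of Theorem \ref{rat} now allows at most one $\sigma$-orbit of simple ordinary $\sigma$-twisted modules. This agrees with the classification in \cite{DZ1}. For even $l$ there is one simple $\sigma$-twisted module. For odd $l$ there are two, which are exchanged by $\sigma$ and have the same traces on even vectors.

\end{document}
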